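\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\title{The critical point is the first singularity of the\\ random-cluster and Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the random-cluster model with $q\geq1$ and summable couplings on any transitive graph, we prove that the partition functions have no zeros near any point of the subcritical phase. Hence the susceptibility, the local probabilities and, on $\Z^d$, the free energy are analytic for $\beta<\beta_c$. On $\Z^d$, for $q>2$ and couplings with a finite moment of some positive order, we also prove that the free energy, as a function of temperature and magnetic field, has no analytic continuation through the critical point, even when the transition is of first order.
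\end{abstract}

\section{Introduction}

\subsection{Definitions and main results}

The random-cluster model \cite{FK} turns the phase transition of the Potts model into a percolation transition; see \cite{Gri} for an account of the theory. In thermodynamics, however, a phase transition is a point where the free energy fails to be analytic. Two classical questions arise. Can there be a singularity before the percolation threshold? And is the threshold itself a singularity of the high-temperature free energy, or can this function be continued into a metastable branch, as at a first-order transition in mean-field theory? This article addresses both questions.

Let $V$ be a countably infinite set with a distinguished vertex $0$, and let $(J_{x,y})$ be non-negative coupling constants indexed by the pairs of distinct vertices, which we call edges. For a finite set $\Lambda\subset V$, a configuration $\omega$ is a subset of the set $\mathcal P_2(\Lambda)$ of edges inside $\Lambda$. Its elements are the open edges, and the connected components of $(\Lambda,\omega)$ are its clusters. We write $C(x)$ for the cluster of $x$, and $C(A)$ for the union of the clusters meeting $A$. The partition function with magnetic field $h$ is the entire function
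\[
Z_\Lambda(\beta,q,h):=\sum_{\omega\subset\mathcal P_2(\Lambda)}\ \prod_{e\in\omega}(e^{\beta J_e}-1)\prod_{C\text{ cluster of }\omega}\big(q-1+e^{h|C|}\big).
\]
For $\beta\geq0$, $q\geq1$ and $h=0$, the normalized terms of this sum define the random-cluster measure $\mu_{\Lambda,\beta,q}$ with free boundary conditions. It has a weak limit $\mu_{V,\beta,q}$ as $\Lambda\uparrow V$. Set
\[
\chi(\beta):=\mu_{V,\beta,q}\big[|C(0)|\big],\qquad \beta_c=\beta_c(q):=\inf\{\beta:\mu_{V,\beta,q}(|C(0)|=\infty)>0\}.
\]
We will refer to the following hypotheses.
\begin{enumerate}[label={\ensuremath{\mathbf{H\arabic*}}},noitemsep]
\item\label{H1} The graph $\{e:J_e>0\}$ is connected, and the bijections of $V$ preserving $J$ act transitively.
\item\label{H2} $|J|:=\sum_xJ_{0,x}<\infty$.
\item\label{H3} $V=\Z^d$ and $J$ is invariant under translations.
\item\label{H4} $\sum_x|x|^\alpha J_{0,x}<\infty$ for some $\alpha\in(0,1]$.
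\end{enumerate}
Under \ref{H1}--\ref{H3}, let $\Lambda_L:=[-L,L]^d\cap\Z^d$. For $\beta\geq0$, $q\geq1$ and real $h$, the free energy
\[
f(\beta,q,h):=\lim_{L\to\infty}|\Lambda_L|^{-1}\log Z_{\Lambda_L}(\beta,q,h)
\]
exists by supermultiplicativity.

\begin{remark}
All four hypotheses hold for the nearest-neighbour model on $\Z^d$, and for $J_{0,x}=|x|^{-s}$ with $s>d$. The first two allow any summable decay, and any connected locally finite transitive graph, amenable or not.
\end{remark}

Our first theorem rules out singularities in the subcritical phase.

\begin{theorem}\label{thm:analytic}
Assume \ref{H1}--\ref{H2}. Let $q_0\geq1$ and $0<\beta_0<\beta_c(q_0)$.
\begin{enumerate}[label=(\roman*),noitemsep]
\item There is a neighbourhood of $(\beta_0,q_0,0)$ in $\mathbb C^3$ on which none of the functions $Z_\Lambda$ vanishes.
\item The functions $\chi(\beta)$, $\mu_{V,\beta,q_0}(x\leftrightarrow y)$ and $\mu_{V,\beta,q_0}(\mathcal A)$, where $\mathcal A$ is any event depending on finitely many edges, are analytic in $\beta$ at $\beta_0$.
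\item If \ref{H3} also holds, then $f$ is jointly analytic at $(\beta_0,q_0,0)$.
\end{enumerate}
\end{theorem}

In particular, for $0<\beta<\beta_c$ and small $h$, we can write $f(\beta,q,h)=\sum_kf_k(\beta)h^k$. Our second theorem shows that this analytic function ends at $\beta_c$, whatever the order of the transition.

\begin{theorem}\label{thm:singular}
Assume \ref{H1}--\ref{H4}, $q>2$ and $\beta_c<\infty$. Then
\begin{equation}\label{eq:blowup}
\lim_{\beta\uparrow\beta_c}\ \sup_{k\geq1}|f_k(\beta)|^{1/k}=\infty.
\end{equation}
Consequently, the germ of $(\beta,h)\mapsto f(\beta,q,h)$ along $(0,\beta_c)\times\{0\}$ has no holomorphic continuation to a neighbourhood of $(\beta_c,0)$.
\end{theorem}

For $q=1$, the analyticity of $\chi$ is a theorem of Kesten \cite{Kes}, extended to transitive long-range models in \cite{GP}. In that case the probability of a cluster is an explicit entire function. For $q>1$ it involves a ratio of partition functions, which has to be controlled at complex parameters. For $q=2$, the Lee--Yang theorem is available for this purpose (see \cite{LP}). For nearest-neighbour models on $\Z^d$, analyticity up to $\beta_c$ was proved for the planar Potts model in \cite{EFSS}, for the Ising model by Ott \cite{Ott}, and for the random-cluster model by D'Alimonte and Gassmann \cite{DG}, whose work is the closest to Theorem~\ref{thm:analytic}. These three proofs rest on exponential mixing and on the geometry of boxes. Exponential mixing fails when $J$ decays polynomially, and Theorem~\ref{thm:analytic} does not even assume that the free and wired measures agree. For $q\notin\{1,2\}$, we know of no earlier result reaching a finite $\beta_c$ for polynomially decaying couplings or for general transitive graphs.

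The impossibility of continuing the free energy through a first-order transition was predicted by Andreev \cite{And} and Fisher \cite{Fis}. Kunz and Souillard \cite{KS} proved an analogue for percolation. Isakov \cite{Isa} proved the prediction for the Ising model at sufficiently low temperature, and Friedli and Pfister \cite{FP} for two-phase Pirogov--Sinai models. The last two proofs need a convergent contour expansion. Theorem~\ref{thm:singular} has no small parameter. It covers, for instance, the first-order transitions of the planar model for every $q>4$ \cite{DGHMT}, and those of the long-range Potts models in \cite{BCC}.

\begin{remark}
Theorem~\ref{thm:singular} concerns continuation in the pair $(\beta,h)$. We do not prove that the restriction $\beta\mapsto f(\beta,q,0)$ has no continuation. Note also that in the planar model with $q>4$, the free measure at $\beta_c$ has exponentially decaying connectivities \cite{DGHMT}. Each $f_k$ then stays bounded as $\beta\uparrow\beta_c$ by Lemma~\ref{lem:moment}, so that \eqref{eq:blowup} cannot be seen at any fixed order.
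\end{remark}

We start from the idea of Aoun \cite{Aou}, who computed the asymptotics of the subcritical two-point function for long-range couplings. He replaced the Simon--Lieb inequality, which is missing for general $q$, by Hutchcroft's bound on the \emph{volume} of a cluster \cite{Hut}, combined with conditioning on one cluster and monotonicity in the remaining domain. We apply this to partition functions. Removing one cluster gives a nonlinear equation for $\log Z_\Lambda$, viewed as a function of $\Lambda$. Monotonicity inverts the linear part of this equation (Lemma~\ref{lem:linear}), and the volume bound makes the remainder quadratically small (Lemma~\ref{lem:criterion}). The induction on ratios of partition functions is in the spirit of Dobrushin \cite{Dob}, and the coupling in Lemma~\ref{lem:linear} is a standard form of disagreement percolation \cite{BM}. The proof of Theorem~\ref{thm:singular} follows Isakov's scheme of truncation and saddle points \cite{Isa,FP}, with Lemma~\ref{lem:criterion} in place of the contour expansion.

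\subsection{Applications to the ferromagnetic Potts model}

For an integer $q\geq2$, the Potts model on $\Lambda$ gives to $\sigma\in\{1,\dots,q\}^\Lambda$ the weight
\[
\exp\Big(\beta\sum_{\{x,y\}\in\mathcal P_2(\Lambda)}J_{x,y}\one_{\sigma_x=\sigma_y}+h\sum_{x\in\Lambda}\one_{\sigma_x=1}\Big).
\]
Expanding the product over edges shows that the total weight is $Z_\Lambda(\beta,q,h)$. The free infinite-volume measure $\PP_{\beta,q}$ at $h=0$ satisfies $\PP_{\beta,q}(\sigma_x=\sigma_y)-\frac1q=\frac{q-1}q\mu_{V,\beta,q}(x\leftrightarrow y)$. Our theorems therefore contain the following statement.

\begin{theorem}
Consider the Potts model on $\Z^d$ with couplings satisfying \ref{H1}--\ref{H3}. For $0<\beta<\beta_c$, the free energy is jointly analytic in the inverse temperature and the field at $(\beta,0)$, and the two-point function and the susceptibility are analytic at $\beta$. If moreover $q\geq3$, $\beta_c<\infty$ and \ref{H4} holds, then this free energy has no holomorphic continuation to a neighbourhood of $(\beta_c,0)$.
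\end{theorem}

\subsection{Background}

We recall three properties, valid for $q\geq1$ (see \cite{Gri}). Fixed parameters are dropped from the notation, and $Z_\emptyset=1$.

\medbreak\noindent\textbf{Markov property.}
Given the states of the edges meeting $S\subset\Lambda$, with those between $S$ and $\Lambda\setminus S$ closed, the configuration in $\Lambda\setminus S$ has law $\mu_{\Lambda\setminus S}$. Put $v_e:=e^{\beta J_e}-1$, and let $w_\beta(S)$ be the sum of $\prod_{e\in\omega}v_e$ over the $\omega\subset\mathcal P_2(S)$ such that $(S,\omega)$ is connected. For $x\in S$,
\begin{equation}\label{eq:cluster}
\mu_{\Lambda}(C(x)=S)=q\,w_\beta(S)\,\frac{Z_{\Lambda\setminus S}(\beta,q,0)}{Z_\Lambda(\beta,q,0)}.
\end{equation}

\medbreak\noindent\textbf{Finite energy.}
Given all other edges, $e$ is open with probability at most $1-e^{-\beta J_e}\leq\beta J_e$. Hence $\beta_c>0$, and a vertex is isolated with probability at least $e^{-\beta|J|}$.

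\medbreak\noindent\textbf{Monotonicity.}
The conditional law of $\mu_\Lambda$ given the states of some edges is stochastically increasing in these states. Moreover, $\mu_{\Lambda,\beta}$ is stochastically increasing in $\Lambda$ and in $\beta$. It follows that the probabilities of $\{|C(x)|\geq n\}$ and $\{x\leftrightarrow y\}$ increase to their infinite-volume values as $\Lambda\uparrow V$, and that these values are left-continuous in $\beta$. Under \ref{H3}, comparing $\Lambda_L$ with a large fixed box around $x$ gives
\begin{equation}\label{eq:average}
\lim_{L\to\infty}\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\mu_{\Lambda_L,\beta}(|C(x)|\geq n)=\mu_{\Z^d,\beta}(|C(0)|\geq n).
\end{equation}

The one deep result that we use is the following.

\begin{theorem}[{\cite[Theorem 1.5]{Hut}}]\label{thm:Hut}
Assume \ref{H1}--\ref{H2} and $q\geq1$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item For $\beta<\beta_c$, there are $c,C>0$ such that $\mu_{V,\beta}(|C(0)|\geq n)\leq Ce^{-cn}$ for all $n$.
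\item If $\beta_c<\infty$, there is $c>0$ such that $\mu_{V,\beta}(|C(0)|=\infty)\geq c(\beta-\beta_c)$ for $\beta\in(\beta_c,\beta_c+1]$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:analytic}}

\subsection{The linear estimate}

Fix $\beta>0$ and $q\geq1$. We first show that if a function of the domain changes little on average when a whole cluster is removed, then it changes little when a single vertex is removed.

\begin{lemma}\label{lem:linear}
Let $F$ be a complex function on the subsets of a finite set $\Lambda$. Suppose that
\[
\big|F(U)-\mu_U[F(U\setminus C(y))]\big|\leq r\qquad\text{for all }y\in U\subset\Lambda.
\]
Then $|F(\Lambda)-F(\Lambda\setminus\{x\})|\leq r\,\mu_\Lambda[|C(x)|]$ for every $x\in\Lambda$.
\end{lemma}

\begin{proof}
We couple $\omega\sim\mu_\Lambda$ and $\omega'\sim\mu_{\Lambda\setminus\{x\}}$. We regard the second measure as $\mu_\Lambda$ conditioned on all edges at $x$ being closed.

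Set $x_1=x$. At step $i$, reveal in both configurations the edges at $x_i$ that are still unknown. In each configuration, they are sampled from its own conditional law given its previously revealed edges. By monotonicity, this can be done so that $\omega'\subset\omega$ on all revealed edges. Put $A_i=\{x_1,\dots,x_i\}$. If some vertex outside $A_i$ is joined to $A_i$ by an edge of $\omega$, let $x_{i+1}$ be the first such vertex in a fixed order. Otherwise set $T=i$, and complete both configurations according to their conditional laws.

Let $\mathcal F_i$ be the information revealed about both configurations in the first $i$ steps. The edges examined at each step are determined by the past. Therefore, given $\mathcal F_i$, the law of $\omega'$ is $\mu_\Lambda$ conditioned on the states in $\omega'$ of the edges meeting $A_i$.

The set $A_T$ is the cluster of $x$ in $\omega$, so $\E[T]=\mu_\Lambda[|C(x)|]$. Let $K_i$ be the union of the clusters of $\omega'$ that meet $A_i$. Then $K_1=\{x\}$. Also $K_T=A_T$, because the edges leaving $A_T$ are closed in $\omega$, hence in $\omega'$. Thus
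\begin{equation}\label{eq:telescope}
F(\Lambda\setminus\{x\})-\mu_\Lambda[F(\Lambda\setminus C(x))]=\sum_{i\geq1}\E\Big[\one_{i<T}\big(F(\Lambda\setminus K_i)-F(\Lambda\setminus K_{i+1})\big)\Big].
\end{equation}
Condition on $\mathcal F_i$ and $K_i$, on the event $\{i<T\}\in\mathcal F_i$. The vertex $x_{i+1}$ is determined. All revealed edges meet $K_i$, so by the Markov property the restriction of $\omega'$ to $U=\Lambda\setminus K_i$ has law $\mu_U$. If $x_{i+1}\in K_i$, then $K_{i+1}=K_i$. Otherwise $K_{i+1}$ is obtained by adding the cluster of $x_{i+1}$ in $U$. In both cases, the conditional expectation of the increment has modulus at most $r$.

Hence \eqref{eq:telescope} has modulus at most $r(\E[T]-1)$. The hypothesis with $U=\Lambda$ and $y=x$ concludes the proof.
\end{proof}

\subsection{Complex cluster weights}

Given a complex function $t$ on the non-empty finite subsets of $V$, set
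\[
\rho(U):=\mu_U\Big[\prod_{C\text{ cluster}}t(C)\Big],\qquad\rho(\emptyset):=1.
\]
The Markov property gives, for $x\in U$,
\begin{equation}\label{eq:recursion}
\rho(U)=\mu_U\big[t(C(x))\,\rho(U\setminus C(x))\big].
\end{equation}
The next lemma is the main tool for both theorems.

\begin{lemma}\label{lem:criterion}
Let $X$ be an integer-valued random variable with mean $\chi<\infty$ that stochastically dominates $|C(x)|$ under $\mu_U$, for all finite $U$ and $x\in U$. Let $0<\delta\leq1/(2\chi^3)$. Suppose that a non-decreasing function $g$ satisfies $\E[g(X)]\leq\delta/(2\chi)$ and
\begin{equation}\label{eq:g}
|t(S)e^{-y}-1+y|\leq g(|S|)\qquad\text{for all $S$ and all $y\in\mathbb C$ with }|y|\leq\delta|S|.
\end{equation}
Then $\rho=e^F$ for a function $F$ such that $F(\emptyset)=0$ and
\begin{equation}\label{eq:Lipschitz}
|F(U)-F(U\setminus\{x\})|\leq\delta\qquad\text{for all finite $U$ and }x\in U.
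\end{equation}
\end{lemma}

\begin{proof}
We construct $F(U)$ by induction on $|U|$, and prove \eqref{eq:Lipschitz} together with
\begin{equation}\label{eq:harmonic}
\big|F(U)-\mu_U[F(U\setminus C(x))]\big|\leq\delta/\chi\qquad\text{for all }x\in U.
\end{equation}
Suppose this has been done for the proper subsets of $U$. For $x\in U$, put
\[
Y_x:=F(U\setminus\{x\})-F(U\setminus C(x)).
\]
By induction, $|Y_x|\leq\delta(|C(x)|-1)$. By \eqref{eq:recursion} and \eqref{eq:g},
\[
\frac{\rho(U)}{\rho(U\setminus\{x\})}=\mu_U\big[t(C(x))e^{-Y_x}\big]=1+u_x,\qquad\text{where}\qquad\big|u_x+\mu_U[Y_x]\big|\leq\frac\delta{2\chi}.
\]
In particular $|u_x|\leq\delta\chi\leq1/2$, so $\rho(U)\neq0$. Define
\[
F(U):=F(U\setminus\{x\})+\log(1+u_x),
\]
using the principal logarithm. Two choices of $x$ give logarithms of $\rho(U)$ that differ by at most $2\delta+2<2\pi$. So the definition does not depend on $x$.

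Since $|\log(1+u)-u|\leq|u|^2$ for $|u|\leq1/2$, the left side of \eqref{eq:harmonic} equals
\[
\big|\log(1+u_x)+\mu_U[Y_x]\big|\leq\delta^2\chi^2+\frac\delta{2\chi}\leq\frac\delta\chi.
\]
Now \eqref{eq:harmonic} holds for $U$ and all its subsets, and Lemma~\ref{lem:linear} gives \eqref{eq:Lipschitz} for $U$.
\end{proof}

\begin{remark}\label{rem:log}
The increments of $F$ are the principal logarithms of the ratios $\rho(U)/\rho(U\setminus\{x\})$. Thus $F$ depends on $t$ but not on $\delta$ or $g$. It is real if $t$ is real, and it inherits any smooth or holomorphic dependence of $t$ on parameters.
\end{remark}

To vary $\beta$, we need to know how $w_\beta(S)$ responds to a change of the edge weights.

\begin{lemma}\label{lem:edges}
Let $\tilde w(S)$ be defined like $w_\beta(S)$, with complex weights $\tilde v_e$ such that $|\tilde v_e-v_e|\leq\eta v_e$ for all $e$. Then
\[
|\tilde w(S)-w_\beta(S)|\leq w_\beta(S)\big(e^{\eta(1+\beta|J|)|S|}-1\big).
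\]
\end{lemma}

\begin{proof}
The left side is at most $w^+(S)-w_\beta(S)$, where $w^+$ has weights $(1+\eta)v_e$. We use a partition scheme as in \cite{Pen}. Order the edges, and group the connected configurations according to their minimal spanning tree $\tau$. The configurations with tree $\tau$ are those between $\tau$ and $\tau\cup\mathcal R(\tau)$, where $\mathcal R(\tau)$ consists of the edges $e\notin\tau$ that are largest in the cycle of $\tau\cup\{e\}$. Hence
\[
w^+(S)=\sum_\tau(1+\eta)^{|S|-1}\prod_{e\in\tau}v_e\prod_{e\in\mathcal R(\tau)}\big(1+(1+\eta)v_e\big),
\]
and $w_\beta(S)$ is the same sum with $\eta=0$. The claim follows from $1+(1+\eta)v_e\leq(1+v_e)e^{\eta\beta J_e}$ and $\sum_{e\in\mathcal P_2(S)}J_e\leq|J||S|$.
\end{proof}

For $\beta'\in\mathbb C$ with $|\beta'-\beta|\leq1$, the weights $\tilde v_e=e^{\beta'J_e}-1$ satisfy the hypothesis of Lemma~\ref{lem:edges} with
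\begin{equation}\label{eq:eta}
\eta=\beta^{-1}e^{(\beta+1)|J|}\,|\beta'-\beta|.
\end{equation}

\subsection{Conclusion}

We apply Lemma~\ref{lem:criterion} at $(\beta_0,q_0)$, with $X$ distributed as $|C(0)|$ under $\mu_{V,\beta_0,q_0}$ and
\[
g(n):=e^{(\delta+\delta^2)n}-1-\delta n.
\]
By Theorem~\ref{thm:Hut}(a), $\E[g(X)]=O(\delta^2)$ as $\delta\to0$. Fix $\delta\leq1/(2\chi^3)$ so small that $\E[g(X)]\leq\delta/(2\chi)$ and $\E[Xe^{2\delta X}]<\infty$. Condition \eqref{eq:g} holds as soon as
\begin{equation}\label{eq:t}
|t(S)-1|\leq e^{\delta^2|S|}-1\qquad\text{for all }S.
\end{equation}

For complex $(\beta,q,h)$, take
\[
t(S):=\frac{w_\beta(S)}{w_{\beta_0}(S)}\cdot\frac{q-1+e^{h|S|}}{q_0},
\]
with $t(S):=1$ if $w_{\beta_0}(S)=0$, in which case $w_\beta(S)=0$ as well. Grouping configurations by their partition into clusters gives
\[
Z_\Lambda(\beta,q,h)=Z_\Lambda(\beta_0,q_0,0)\,\rho(\Lambda).
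\]
The second factor of $t(S)$ differs from $1$ by at most $e^{(|q-q_0|+|h|)|S|}-1$. Together with Lemma~\ref{lem:edges} and \eqref{eq:eta}, this shows that \eqref{eq:t} holds on a polydisc centred at $(\beta_0,q_0,0)$. Lemma~\ref{lem:criterion} now proves (i).

On this polydisc, $|F(\Lambda)|\leq\delta|\Lambda|$. Under \ref{H3}, the holomorphic functions $F(\Lambda_L)/|\Lambda_L|$ converge at the real points with $q\geq q_0$, which form a set of uniqueness. By Vitali's theorem they converge locally uniformly. This proves (iii), and shows that the Taylor coefficients of $|\Lambda_L|^{-1}\log Z_{\Lambda_L}$ converge to those of $f$.

For (ii), take $q=q_0$ and $h=0$. By (i), the finite-volume probabilities extend holomorphically to a fixed disc around $\beta_0$. The quantities in (ii) are limits of their finite-volume versions for real $\beta$. By Vitali's theorem, it suffices to bound these versions on a disc, uniformly in $\Lambda$. By \eqref{eq:cluster},
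\[
|\mu_{\Lambda,\beta}(C(x)=S)|=\mu_{\Lambda,\beta_0}(C(x)=S)\,\Big|t(S)\frac{\rho(\Lambda\setminus S)}{\rho(\Lambda)}\Big|\leq\mu_{\Lambda,\beta_0}(C(x)=S)\,e^{2\delta|S|}.
\]
So $\mu_{\Lambda,\beta}[|C(0)|]$ and $\mu_{\Lambda,\beta}(x\leftrightarrow y)$ have modulus at most $\E[Xe^{2\delta X}]$.

Finally, suppose that $\mathcal A$ depends only on the edges inside a finite set $B\subset\Lambda$. Multiply the weight of each $e\in\mathcal P_2(B)$ by a complex number $s_e$. By Lemma~\ref{lem:edges}, \eqref{eq:t} still holds when $\beta$ and the $s_e$ lie in small fixed discs around $\beta_0$ and $1$. The value $\rho(\Lambda\setminus B)$ does not depend on the $s_e$. Using \eqref{eq:Lipschitz} with and without these factors, we get
\[
\Big|\mu_{\Lambda,\beta}\Big[\prod_{e\in\omega\cap\mathcal P_2(B)}s_e\Big]\Big|\leq e^{2\delta|B|}.
\]
The expression inside the modulus is a polynomial of degree at most one in each $s_e$, and it is bounded on a fixed polydisc. Its coefficients are therefore bounded uniformly in $\Lambda$ and $\beta$. They are the probabilities of the configurations on $\mathcal P_2(B)$, so (ii) follows.\qed

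\section{Proof of Theorem \ref{thm:singular}}

A holomorphic continuation would bound $\sup_k|f_k(\beta)|^{1/k}$ near $\beta_c$ by Cauchy's estimates. So we only have to prove \eqref{eq:blowup}.

Throughout this section, $X$ has the law of $|C(0)|$ under $\mu_{\Z^d,\beta_c}$, and may be infinite. It dominates $|C(x)|$ under $\mu_{U,\beta}$ for all $\beta\leq\beta_c$. We write $[z^k]$ for the coefficient of $z^k$ in a Taylor series at $0$.

Let $\xi$ be equal to $1$ with probability $1/q$, and to $-1/(q-1)$ otherwise. Then $\E[\xi]=0$ and, since $q>2$, $\E[\xi^k]>0$ for all $k\geq2$. With $z=(1-1/q)h$,
\[
\frac{q-1+e^{hn}}q=e^{hn/q}\,t_z(n),\qquad\text{where}\qquad t_z(n):=\E[e^{\xi nz}].
\]
For $z$ near $0$, let $F_z(U):=\log\mu_{U,\beta}[\prod_Ct_z(|C|)]$, with $F_0(U)=0$. Then
\[
\log Z_U(\beta,q,h)=\log Z_U(\beta,q,0)+h|U|/q+F_z(U).
\]
By the convergence of Taylor coefficients proved above, for $0<\beta<\beta_c$ and $k\geq2$,
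\begin{equation}\label{eq:tildef}
\tilde f_k(\beta):=(1-1/q)^{-k}f_k(\beta)=\lim_{L\to\infty}|\Lambda_L|^{-1}[z^k]F_z(\Lambda_L).
\end{equation}

If some moment of $X$ is infinite, we show that one coefficient diverges. Otherwise, we show that very large clusters make infinitely many coefficients too big.

\subsection{The case of an infinite moment}

\begin{lemma}\label{lem:moment}
Let $j\geq1$. If $j\geq2$, assume that $\E[X^{j-1}]<\infty$. Then, uniformly in $\beta\in(0,\beta_c)$,
\[
\tilde f_{j+1}(\beta)=\frac{\E[\xi^{j+1}]}{(j+1)!}\,\mu_{\Z^d,\beta}\big[|C(0)|^j\big]+O(1).
\]
\end{lemma}

\begin{proof}
We claim that for $l\leq j-1$, the coefficient $[z^l](F_z(U)-F_z(U\setminus\{x\}))$ is bounded uniformly in $\beta$, $U$ and $x$. It vanishes for $l=0,1$, since $t_z(n)=1+O(z^2)$.

Let $2\leq l\leq j-1$, and assume the claim for smaller orders. Put
\[
Y:=F_z(U)-F_z(U\setminus C(x)),\qquad W:=\xi|C(x)|z-Y,
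\]
where $C(x)$ is sampled from $\mu_U$ independently of $\xi$. By \eqref{eq:recursion}, $\E[e^W]=1$. Hence
\[
F_z(U)-\mu_U[F_z(U\setminus C(x))]=-\E[W]=\E[e^W-1-W].
\]
As $W$ has no constant term, $[z^l](e^W-1-W)$ is a polynomial of degree at most $l$ in the coefficients of $W$ of order less than $l$. Each of these is $O(|C(x)|)$ by induction. So the coefficient of $z^l$ in the last display is $O(\E[X^l])$. Lemma~\ref{lem:linear}, applied to $[z^l]F_z$, proves the claim.

Now take $U=\Lambda$. Differentiating the product over clusters and using the Markov property,
\[
\partial_zF_z(\Lambda)=\sum_{S}\mu_\Lambda(S\text{ is a cluster})\,\partial_zt_z(|S|)\,e^{F_z(\Lambda\setminus S)-F_z(\Lambda)}=\sum_{x\in\Lambda}\E\big[\xi e^{\xi|C(x)|z}e^{-Y}\big].
\]
Therefore
\[
(j+1)[z^{j+1}]F_z(\Lambda)=\sum_{x\in\Lambda}\sum_{i=0}^j\frac{\E[\xi^{i+1}]}{i!}\,\mu_\Lambda\Big[|C(x)|^i\,[z^{j-i}]e^{-Y}\Big].
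\]
The term $i=0$ vanishes. For $1\leq i\leq j-1$, the claim and $Y=O(z^2)$ give $[z^{j-i}]e^{-Y}=O(|C(x)|^{\lfloor(j-i)/2\rfloor})$, so the term is $O(\E[X^{j-1}])$. The term $i=j$ gives the main contribution, by \eqref{eq:average}, \eqref{eq:tildef} and dominated convergence.
\end{proof}

If $X$ has an infinite moment, let $j\geq1$ be the smallest integer with $\E[X^j]=\infty$. By left-continuity, $\mu_{\Z^d,\beta}[|C(0)|^j]\to\infty$ as $\beta\uparrow\beta_c$. Lemma~\ref{lem:moment} then gives \eqref{eq:blowup}.

\emph{From now on, we assume that all moments of $X$ are finite.}

\subsection{Lower bound on the critical tail}

Set $\psi(n):=-\log\PP(X\geq n)$. This function is finite and non-decreasing. We have $\psi(2)>0$ by finite energy, and $\psi(n)/\log n\to\infty$ by our assumption. The next lemma is the only place where \ref{H4} is used.

\begin{lemma}\label{lem:tail}
Let $b:=\alpha/(3d)$. Then $\inf_{n\geq2}\psi(n)/n^{1-b}=0$.
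\end{lemma}

\begin{proof}
Suppose that $\psi(n)\geq cn^{1-b}$ for some $c>0$ and all $n\geq2$. Let $\Lambda=\Lambda_L$ with $L$ large, and put $\varepsilon:=\frac c4|\Lambda|^{-b}$. All constants below are independent of $L$. For $n\leq|\Lambda|$ we have $2\varepsilon n\leq\frac c2n^{1-b}$. Hence there is $K\geq1$ such that
\[
\mu_{U,\beta_c}\big[e^{2\varepsilon|C(x)|}\big]\leq K\qquad\text{for all }x\in U\subset\Lambda.
\]

Let $\beta:=\beta_c+c'\varepsilon$. For a small constant $c'>0$, Lemma~\ref{lem:edges} and \eqref{eq:eta} give $w_\beta(S)\leq e^{\varepsilon|S|}w_{\beta_c}(S)$ for all $S$. Moreover,
\[
\partial_\beta\log Z_U(\beta,q,0)=\sum_{e\in\mathcal P_2(U):\,J_e>0}\frac{J_e}{1-e^{-\beta J_e}}\,\mu_{U,\beta}(e\text{ is open})
\]
is increasing in $U$, so $Z_{U\setminus S}/Z_U$ is non-increasing in $\beta$. By \eqref{eq:cluster}, we get $\mu_{U,\beta}[e^{\varepsilon|C(x)|}]\leq K$ for all $x\in U\subset\Lambda$. Revealing the clusters of the vertices of a set $A\subset\Lambda$ one at a time then gives
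\begin{equation}\label{eq:set}
\mu_{\Lambda,\beta}\big[e^{\varepsilon|C(A)|}\big]\leq K^{|A|}.
\end{equation}

Take a finite $\Lambda'\supset\Lambda$, and condition $\mu_{\Lambda',\beta}$ on the edges outside $\mathcal P_2(\Lambda)$. Let $A$ be the set of vertices of $\Lambda$ with an open edge to $\Lambda'\setminus\Lambda$. The induced boundary condition only identifies vertices of $A$. So the conditional law in $\Lambda$ has density at most $q^{|A|}$ with respect to $\mu_{\Lambda,\beta}$. By \eqref{eq:set} and Jensen's inequality, the conditional mean number of vertices connected to $A$ inside $\Lambda$ is at most $\varepsilon^{-1}|A|\log(qK)$. These vertices include every $x\in\Lambda$ with $|C(x)|>|\Lambda|$. By finite energy and \ref{H4},
\[
\mu_{\Lambda',\beta}[|A|]\leq\beta\sum_{x\in\Lambda,\,y\notin\Lambda}J_{x,y}\leq C|\Lambda|\sum_yJ_{0,y}\min(1,|y|/L)\leq C'|\Lambda|L^{-\alpha}.
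\]
Letting $\Lambda'\uparrow\Z^d$ and dividing by $|\Lambda|$, we obtain
\[
\mu_{\Z^d,\beta}(|C(0)|=\infty)=O(\varepsilon^{-1}L^{-\alpha}).
\]
With Theorem~\ref{thm:Hut}(b), this gives $\varepsilon^2=O(L^{-\alpha})$. But $\varepsilon^2$ is of order $L^{-2\alpha/3}$, a contradiction.
\end{proof}

For $n\geq2$, define
\[
a_n:=\min_{2\leq m\leq n}\frac{\psi(m)}m.
\]
This is roughly the largest $|z|$ for which clusters of size at most $n$ remain unlikely after reweighting by $t_z$. The sequence $(a_n)$ is non-increasing, and $a_n\geq\psi(2)/n$. By Lemma~\ref{lem:tail}, $\inf_nn^ba_n=0$, so $a_n\to0$. Furthermore,
\begin{equation}\label{eq:nan}
(na_n)\text{ is non-decreasing}\qquad\text{and}\qquad na_n/\log n\to\infty.
\end{equation}
Indeed, $(n+1)a_{n+1}=\min\{(n+1)a_n,\psi(n+1)\}\geq na_n$. Distinguishing $m<\sqrt n$ from $m\geq\sqrt n$ gives $na_n\geq\min\{\psi(2)\sqrt n,\psi(\lceil\sqrt n\rceil)\}$.

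We now select the scales at which the coefficients will be estimated.

\begin{lemma}\label{lem:scales}
There are $\lambda>1$ and $\gamma\in(0,1)$ such that, for infinitely many $N$, some integer $n\in(N,\lambda N]$ satisfies
\begin{equation}\label{eq:scales}
\psi(n)\leq\big(1+\log(n/N)-\gamma\big)Na_N.
\end{equation}
\end{lemma}

\begin{proof}
Take $\lambda>1$ close enough to $1$ that
\[
\gamma:=\min\{1-\lambda^{-b},\ 1+\log\lambda-\lambda^{1-b}\}>0.
\]
By concavity, $1+\log u-\lambda^{-b}u\geq\gamma$ for all $u\in[1,\lambda]$.

Suppose that $a_{\lfloor\lambda N\rfloor}\geq\lambda^{-b}a_N$ for all large $N$. Starting from a large $N_0$, the sequence $N_{i+1}=\lfloor\lambda N_i\rfloor$ is of order $\lambda^i$, and $a_{N_i}\geq\lambda^{-bi}a_{N_0}$. Since $(a_n)$ is monotone, this gives $\inf_nn^ba_n>0$, which is false.

Hence $a_{\lfloor\lambda N\rfloor}<\lambda^{-b}a_N$ for infinitely many $N$. For such $N$, the minimum defining $a_{\lfloor\lambda N\rfloor}$ is attained at some $n>N$, and $\psi(n)\leq\lambda^{-b}(n/N)Na_N$. Taking $u=n/N$ gives \eqref{eq:scales}.
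\end{proof}

\subsection{Truncation of the cluster size}

Fix
\[
\eta:=\frac{\gamma}{6(1+\log\lambda)},\qquad R_n:=(1-\eta)a_n.
\]
For $n\geq2$ and $s\in[0,1]$, give a cluster of size $m$ the weight $t_z(m)$ if $m<n$, the weight $s\,t_z(n)$ if $m=n$, and the weight $0$ if $m>n$. Let $\rho^{n,s}_z$ be the corresponding function $\rho$. As $n$ and $s$ increase, clusters are switched on in order of size.

\begin{lemma}\label{lem:truncated}
For every $\kappa\in(0,\eta)$, there is $n_0$ such that the following holds for all $n\geq n_0$, $s\in[0,1]$ and $\beta\in(0,\beta_c]$. On the disc $|z|<R_n$, we have $\rho^{n,s}_z=\exp F^{n,s}_z$, where $F^{n,s}_z$ is holomorphic in $z$, real for real $z$, and zero on the empty set. Moreover, for all finite sets $S\subset U$,
\[
|F^{n,s}_z(U)-F^{n,s}_z(U\setminus S)|\leq\kappa R_n|S|,\qquad|F^{n,s}_0(U)-F^{n,s}_0(U\setminus S)|\leq|S|/n.
\]
\end{lemma}

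\begin{proof}
Let $|z|\leq R$ and $|y|\leq\delta m$. Since $\E[\xi]=0$, we have $t_z(m)e^{-y}-1+y=\E[e^W-1-W]$, where $W=\xi mz-y$ satisfies $|W|\leq(R+\delta)m$. So the truncated weights satisfy \eqref{eq:g} with
\[
g(m):=(R+\delta)^2(m\wedge n)^2e^{(R+\delta)(m\wedge n)}+(1+\delta m)\one_{m\geq n}.
\]
We use the two choices $(R,\delta)=(R_n,\kappa R_n)$ and $(R,\delta)=(0,1/n)$. For both, $\delta\to0$ and $1/n=O(\delta)$. Hence $\E[(1+\delta X)\one_{X\geq n}]=O(n^{-2})=O(\delta^2)$.

For the second choice, the first term of $g(X)$ has mean at most $e\delta^2\E[X^2]$. For the first choice, $(R+\delta)m\leq(1-\eta^2)\psi(m)$ whenever $2\leq m\leq n$. Since $\PP(X\wedge n=m)\leq e^{-\psi(m)}$, the first term has mean at most
\[
(R+\delta)^2\Big(e^{R+\delta}+\sum_{m\geq2}m^2e^{-\eta^2\psi(m)}\Big)=O(\delta^2).
\]
The series converges because $\psi(m)/\log m\to\infty$.

In both cases $\E[g(X)]=O(\delta^2)$. For large $n$, Lemma~\ref{lem:criterion} and Remark~\ref{rem:log} give the result.
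\end{proof}

The next lemma shows that each large cluster contributes positively to the coefficient of $z^k$.

\begin{lemma}\label{lem:saddle}
There are $\kappa\in(0,\eta)$ and $k_0\geq2$, depending only on $\eta$ and $q$, with the following property. Let $Y$ be holomorphic on $|z|<R$, real for real $z$, and such that $|Y|\leq\kappa nR$. If $k_0\leq k\leq(1-\eta)nR$, then
\[
[z^k]\big(t_z(n)e^{-Y(z)}\big)\geq e^{-Y(0)}\,(n/k)^k\,e^{(1-\eta)k}.
\]
\end{lemma}

\begin{proof}
Put $D(\zeta):=(Y(0)-Y(k\zeta/n))/k$, which is holomorphic on $|\zeta|<1+\eta$. Schwarz's lemma gives $|D(\zeta)|\leq2\kappa|\zeta|$. So $D$ and its first three derivatives are $O(\kappa)$ on $|\zeta|\leq1+\eta/2$. Here and below, implicit constants depend only on $\eta$. We have
\[
[z^k]\big(t_z(n)e^{-Y(z)}\big)=e^{-Y(0)}\Big(\frac nk\Big)^k\Big(\frac1qI_1+\frac{q-1}qI_2\Big),
\]
where the real numbers $I_1$ and $I_2$ are
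\[
I_1:=[\zeta^k]e^{k(\zeta+D(\zeta))},\qquad I_2:=[\zeta^k]e^{k(-\zeta/(q-1)+D(\zeta))}.
\]
Cauchy's estimate on the unit circle gives $|I_2|\leq e^{k(1/(q-1)+2\kappa)}$.

Let $G(\zeta):=\zeta+D(\zeta)$. For small $\kappa$, the intermediate value theorem gives a real $r=1+O(\kappa)$ with $rG'(r)=1$. Then
\[
I_1=\frac{e^{kG(r)}}{2\pi r^k}\int_{-\pi}^\pi e^{k\Phi(\theta)}\,d\theta,\qquad\Phi(\theta):=G(re^{i\theta})-G(r)-i\theta.
\]
We have $\Phi(0)=\Phi'(0)=0$ and $\Phi''(\theta)=-e^{i\theta}+O(\kappa)$. Hence, for small $\kappa$,
\[
\operatorname{Re}\Phi(\theta)=\cos\theta-1+O(\kappa\theta^2)\leq-\theta^2/6\qquad\text{on }[-\pi,\pi].
\]
Also $\Phi(\theta)=-\sigma\theta^2/2+O(|\theta|^3)$, where $\sigma=1+O(\kappa)$ is real. Rescaling $\theta$ by $\sqrt k$, these two bounds show that $\sqrt k\int e^{k\Phi}=\sqrt{2\pi/\sigma}+o(1)$ as $k\to\infty$, uniformly in $Y$. Thus $I_1\geq\frac14k^{-1/2}e^{k(1-O(\kappa))}$ for large $k$.

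Since $1/(q-1)<1$, the lemma follows by taking $\kappa$ small and then $k_0$ large.
\end{proof}

\subsection{Conclusion}

Fix $\kappa$ and $k_0$ from Lemma~\ref{lem:saddle}, and then $n_0$ from Lemma~\ref{lem:truncated}. Let $N\geq n_0$ and $n\in(N,\lambda N]$ satisfy \eqref{eq:scales}, and set
\[
M:=Na_N,\qquad k:=\lfloor(1-\eta)NR_N\rfloor=\lfloor(1-\eta)^2M\rfloor.
\]
We take $N$ so large that $R_N\leq1$, $k\geq k_0$ and $k\geq(1-2\eta)M$.

Let $0<\beta<\beta_c$, and let $\Lambda=\Lambda_L$ with $|\Lambda|\geq n$. By the Markov property, for $m>N$,
\[
\partial_sF^{m,s}_z(\Lambda)=\sum_{S\subset\Lambda:\,|S|=m}\mu_\Lambda(S\text{ is a cluster})\,t_z(m)\,e^{-Y_{S,s}(z)},
\]
where $Y_{S,s}(z):=F^{m,s}_z(\Lambda)-F^{m,s}_z(\Lambda\setminus S)$. Near $z=0$, Remark~\ref{rem:log} gives $F^{m,0}_z=F^{m-1,1}_z$ and $F^{|\Lambda|,1}_z(\Lambda)=F_z(\Lambda)$. Integrating in $s$ and summing over $m$, we get
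\begin{equation}\label{eq:decomposition}
F_z(\Lambda)=F^{N,1}_z(\Lambda)+\sum_{S\subset\Lambda:\,|S|>N}\mu_\Lambda(S\text{ is a cluster})\int_0^1t_z(|S|)\,e^{-Y_{S,s}(z)}\,ds.
\end{equation}
We estimate the coefficient of $z^k$ in each term, using the disc on which that term is holomorphic.

The first term has modulus at most $|\Lambda|$ on $|z|<R_N$. Its coefficient is therefore at least $-|\Lambda|R_N^{-k}$.

For $|S|=m>N$, Lemma~\ref{lem:truncated} gives $|Y_{S,s}|\leq\kappa mR_m$ on $|z|<R_m$, and $|Y_{S,s}(0)|\leq1$. By \eqref{eq:nan}, $k\leq(1-\eta)mR_m$. So Lemma~\ref{lem:saddle} shows that the coefficient of the integral is at least $e^{-1}(m/k)^ke^{(1-\eta)k}$.

These contributions are all positive, and we keep only those with $m\geq n$. Since
\[
\sum_{S:\,|S|\geq n}|S|^k\mu_\Lambda(S\text{ is a cluster})\geq n^{k-1}\sum_{x\in\Lambda}\mu_\Lambda(|C(x)|\geq n),
\]
we deduce from \eqref{eq:decomposition} that
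\[
[z^k]F_z(\Lambda)\geq\frac1{en}\Big(\frac nk\Big)^ke^{(1-\eta)k}\sum_{x\in\Lambda}\mu_\Lambda(|C(x)|\geq n)-|\Lambda|R_N^{-k}.
\]
Divide by $|\Lambda|$, let $L\to\infty$, and then let $\beta\uparrow\beta_c$. Using \eqref{eq:average}, \eqref{eq:tildef}, left-continuity and $k\leq NR_N$, we obtain
\begin{equation}\label{eq:final}
\liminf_{\beta\uparrow\beta_c}\tilde f_k(\beta)\geq R_N^{-k}\big(e^{Q}-1\big),\qquad Q:=k\big(1-\eta+\log(n/N)\big)-\psi(n)-\log(en).
\end{equation}
By \eqref{eq:scales}, the bounds $(1-2\eta)M\leq k\leq M$ and the choice of $\eta$,
\[
Q\geq\big(\gamma-3\eta(1+\log\lambda)\big)M-\log(e\lambda N)=\tfrac12\gamma M-\log(e\lambda N).
\]
By \eqref{eq:nan}, this exceeds $\log2$ for large $N$. Hence \eqref{eq:tildef} and \eqref{eq:final} give, for infinitely many $N$,
\[
\liminf_{\beta\uparrow\beta_c}\ \sup_{j\geq1}|f_j(\beta)|^{1/j}\geq\frac{1-1/q}{R_N}.
\]
Since $R_N\to0$, this proves \eqref{eq:blowup}.\qed

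\end{document}
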